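# Prime divisors of generic linear recurrences without the Riemann hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ be a nonzero integer linear recurrence whose characteristic polynomial has degree $d$ and Galois group $S_d$. We prove unconditionally that if $d\ge16$, then the primes dividing $u$ have positive lower density. This lower density is $1-O((\log d)^2/d)$, and the same bounds hold for the primes modulo which $u$ takes every value. Previously, positivity was known only under the Generalized Riemann Hypothesis (GRH), with the bound $1/(d-1)$. Under GRH we improve that bound for every $d\ge4$, and for $d=4$ we obtain the predicted bound $23/24$.

## 1. Introduction

Let $u=(u_n)_{n\ge0}$ be a linear recurrence sequence of integers. A prime *divides* $u$ if it divides a nonzero term. Pólya showed that, outside degenerate cases, there are infinitely many such primes. It is a long-standing problem to show that they have positive density.

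### Previous results

For order two, the density is known unconditionally for special sequences such as the Lucas numbers [La]. The general results assume GRH [St, MS]. Murty, Séguin and Stewart [MSS] proved unconditionally that there are $\gg\log x$ prime divisors up to $x$.

For order $d\ge3$, Ballot [Ba] treated some special families. Call $u$ *generic* if it is not identically zero and its characteristic polynomial has Galois group $S_d$. Almost all monic integer polynomials of degree $d$ have this group.

- Roskam [R2] proved positive lower density for generic sequences, assuming a generalization of Artin's conjecture that is not known even under GRH.
- The best previous result is due to Järviniemi [J1]: **under GRH**, the prime divisors of a non-degenerate generic sequence have lower density at least $1/(d-1)$. He uses the primes of factorization type $(1,d-1)$, notes that his argument handles no other type, and suggests that the bound should be $1-1/d!$.

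For $d\in\{4,6\}$, the paper [J2] gives equidistribution results under GRH for at least one sequence in any sufficiently large independent family. The recent preprint [OA] finds unconditionally $\gg x/(\log x)^2$ primes with a given integer primitive root. It does not give positive density, and we do not use it. To my knowledge, positive density for generic recurrences was not known unconditionally for any order.

### New results

**Theorem A (unconditional).** *Let $P\in\mathbb Z[X]$ be monic of degree $d\ge16$ with Galois group $S_d$. Let $u$ be an integer sequence with characteristic polynomial $P$, not identically zero. Let $\delta(u)$ be the lower density of the set of primes $p$ such that $u$ takes every value modulo $p$. Then*
$$\delta(u)>0\qquad\text{and}\qquad \delta(u)\ge1-C\,\frac{(\log d)^2}{d},$$
*where $C$ is an absolute constant. In particular, both bounds hold for the prime divisors of $u$. The same is true for Galois group $A_d$ and $d\ge19$.*

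For example, by [Os] this applies to every nonzero integer solution of $u_{n+d}=u_{n+1}+u_n$ with $d\ge16$.

Theorem A follows from a criterion that does not require irreducibility. From now on, the minimal characteristic polynomial $P\in\mathbb Z[X]$ of $u$ is monic and squarefree, of degree $d\ge3$, with $P(0)\ne0$. Let $R$ be its set of roots, $F$ its splitting field, and $G=\operatorname{Gal}(F/\mathbb Q)$. We use the following independence hypothesis, which is automatic for generic sequences of order at least four (Lemma 1).

> **(I)** If integers $k_\alpha$ satisfy $\sum_{\alpha\in R}k_\alpha=0$ and $\prod_\alpha\alpha^{k_\alpha}$ is a root of unity, then all $k_\alpha=0$.

For $\sigma\in G$, let $\mathcal P_\sigma$ be the set of unramified primes whose Frobenius class contains $\sigma$. The *cycles* of $\sigma$ are its orbits on $R$, including fixed points. For a cycle $C$, let $D(C)$ be the set of positive divisors of $|C|$ that divide the length of no other cycle, and put
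$$r(C)=\sum_{e\in D(C)}\varphi(e).$$

**Theorem B (unconditional).** *Assume (I). Suppose that $\sigma\in G$ has three distinct cycles $C_1,C_2,C_3$ with*
$$\theta:=\sum_{j=1}^3\frac1{r(C_j)+1}<\frac23 .$$
*Then $u$ takes every value modulo $p$ for all but $O_u(x^{\kappa})$ primes $p\le x$ in $\mathcal P_\sigma$, where $\kappa=9/(11-3\theta)<1$.*

For small orders we improve the conditional result.

**Theorem C.** *Assume GRH and (I). Suppose that $\sigma\in G$ has exactly two cycles, or has exactly one cycle of even length. Then all primes in $\mathcal P_\sigma$ outside a set of density zero divide $u$.*

The proportion of elements of $S_d$ with exactly two cycles is $\frac1d\sum_{j<d}\frac1j$, which exceeds $1/(d-1)$ for $d\ge4$. For generic sequences of orders $4,5,6$, Theorem C gives lower densities at least
$$23/24,\qquad 1/2,\qquad 619/720,$$
in place of $1/3$, $1/4$, $1/5$. Every non-identity element of $S_4$ satisfies the hypothesis, so Järviniemi's prediction holds for $d=4$ under GRH.

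The unconditional problem for $3\le d\le15$ remains open. We also do not prove that the natural density exists.

### Method

Our set-up resembles the index map of Järviniemi and Perucca [JP]. There one fixes a Frobenius condition and recasts an Artin-type problem as a condition on the simultaneous sizes of the reductions of several finitely generated groups.

A recurrence appears to involve only one cyclic group. Once the Frobenius element is fixed, however, suitable substitutions for $n$ produce four groups that can be varied independently, of ranks $2$, $r(C_1)$, $r(C_2)$, $r(C_3)$. This extends the norm substitution of [J1]. It uses the fact that the Frobenius conjugates of an element are among its powers, as in [GS].

We show that $u$ is surjective modulo $p$ as soon as the product of four associated sizes reaches $p^3$. This condition is weak enough to follow from an extension of the large-prime step in the proof of [JP, Theorem 4.1]. That step goes back to Hooley [Ho] and needs no Riemann hypothesis.

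## 2. Set-up

Write
$$u_n=\sum_{\alpha\in R}\beta_\alpha\alpha^n .$$
The coefficients $\beta_\alpha\in F$ are nonzero because $P$ is minimal. By uniqueness, $\tau(\beta_\alpha)=\beta_{\tau\alpha}$ for $\tau\in G$.

**Lemma 1.** *Hypothesis (I) holds if $G=S_d$ with $d\ge4$, or $G=A_d$ with $d\ge5$.*

*Proof.* The vectors $(k_\alpha)$ in (I) span a $G$-stable subspace of the sum-zero subspace of $\mathbb Q^R$. The latter is irreducible because $G$ is $2$-transitive. So if (I) fails, every quotient $\alpha/\alpha'$ of roots is a root of unity. It is then fixed by $[G,G]=A_d$. A $3$-cycle that fixes $\alpha'$ and moves $\alpha$ gives a contradiction. ∎

Fix $\sigma\in G$, of order $m$. For $f=\sum f_iX^i\in\mathbb Z[X]$, put
$$\alpha^{[f]}=\prod_i(\sigma^i\alpha)^{f_i}.$$
Suppose that $\alpha\in R$ lies in a cycle of length $c$. Then $\alpha^{[f]}=1$ whenever $X^c-1$ divides $f$. Conversely, (I) gives
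$$f(1)=0\ \text{ and }\ \alpha^{[f]}\text{ is a root of unity}\quad\Longrightarrow\quad X^c-1\mid f. \tag{1}$$

Put $\Psi_0=(X^m-1)/(X-1)$. For every $\alpha$ in a cycle $C$,
$$\alpha^{[\Psi_0]}=\lambda_C:=\Big(\prod_{\alpha'\in C}\alpha'\Big)^{m/|C|}. \tag{2}$$
Each $\lambda_C$ is fixed by $\sigma$ and is a monomial of total degree $m$ in the roots.

For each $p\in\mathcal P_\sigma$, fix a prime $\mathfrak P$ of $F$ above $p$ with Frobenius element $\sigma$. We discard the finitely many $p$ above which some $\alpha$ or $\beta_\alpha$ is not a unit. Every $\mathfrak P$-integral element fixed by $\sigma$ reduces into $\mathbb F_p$, and
$$\alpha^{f(p)}\equiv\alpha^{[f]}\pmod{\mathfrak P}. \tag{3}$$

The sequence $u_n\bmod p$ is purely periodic, so we may allow all $n\in\mathbb Z$. By (I) and the Skolem–Mahler–Lech theorem, $u$ has only finitely many zero terms. Hence $p$ divides $u$ as soon as $u_n\equiv0\pmod p$ for some $n\in\mathbb Z$.

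## 3. Value sets modulo primes

We use the theorem of Evertse [Ev] and van der Poorten–Schlickewei [PS] in the following form.

> **Unit equation theorem.** Let $\Gamma\subset F^\times$ be a finitely generated group and let $K\ge2$. There is a finite set $U$ with the following property. If $y_1+\dots+y_k=0$ with $k\le K$ and $y_i\in\Gamma$, and no proper nonempty subsum vanishes, then every $y_i/y_j$ lies in $U$.

For $c=1$, the next lemma is the classical bound for reductions of a finitely generated group [Ho, Ma]. The second half of the proof is the argument of Gallagher's larger sieve [Ga].

**Lemma 2.** *Let $r\ge1$, and let $\chi_1,\dots,\chi_c:\mathbb Z^r\to F^\times$ be injective homomorphisms such that $\chi_i/\chi_1$ has infinite image for $i\ne1$. Let $b_1,\dots,b_c\in F^\times$ and*
$$t(v)=\sum_{i=1}^cb_i\chi_i(v).$$
*Consider the primes $\mathfrak P$ of $F$ at which all $b_i$ and all $\chi_i(v)$ are units. For $Y\ge1$, the number of these primes for which $t$ takes at most $Y$ values modulo $\mathfrak P$ is $O(Y^{1+1/r})$, with a constant independent of $Y$.*

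*Proof.* We first show that $t$ takes $\gg B^r$ distinct values on $\{1,\dots,B\}^r$ for large $B$.

Apply the unit equation theorem with $K=2c$ to the group generated by $-1$, the $b_i$ and the images of the $\chi_i$. Call $v$ *bad* if
$$\frac{b_i\chi_i(v)}{b_1\chi_1(v)}\in U\quad\text{for some }i\ne1.$$
The bad vectors lie in finitely many cosets of subgroups of rank less than $r$. So the box contains $O(B^{r-1})$ of them.

Suppose that $v$ is not bad and $t(v)=t(v')$. Split the $2c$ terms of $t(v)-t(v')$ into minimal vanishing subsums. The subsum containing $b_1\chi_1(v)$ contains another term. Since $v$ is not bad, this term is $-b_j\chi_j(v')$ for some $j$. Its quotient by $b_1\chi_1(v)$ lies in $U$. By injectivity, there are at most $c|U|$ possibilities for $v'$. This proves the claim.

We can therefore choose an integer $B\ll Y^{1/r}$ and a set $S$ of $M=\lceil2Y\rceil$ distinct values of $t$ on $\{1,\dots,B\}^r$. Suppose that $t$ takes at most $Y$ values modulo $\mathfrak P$. By Cauchy–Schwarz, the number of ordered pairs $s\ne s'$ in $S$ with $s\equiv s'\pmod{\mathfrak P}$ is at least
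$$M^2/Y-M\ge M^2/(2Y).$$

On the other hand, there is a fixed positive integer $\Delta$ such that each $\Delta^B(s-s')$ is a nonzero algebraic integer whose conjugates have absolute value at most $e^{O(B)}$. Taking norms shows that it is divisible by $O(B)$ prime ideals. Thus the number of primes in question is
$$\ll\frac{M^2B}{M^2/(2Y)}\ll Y^{1+1/r}.\qquad∎$$

## 4. An equation over $\mathbb F_p$

The next lemma is a Fourier argument of the kind used for sum-product equations, as in [Sa]. Its useful feature is that $N$ is the order of the group generated by *both* quotients. This lets us apply Lemma 2 with rank two.

**Lemma 3.** *Let $x_1,x_2,x_3\in\mathbb F_p^\times$, and let $N$ be the order of $\langle x_1/x_3,\,x_2/x_3\rangle$. Let $A_1,A_2,A_3\subset\mathbb F_p$ satisfy*
$$N|A_1||A_2||A_3|\ge p^3 .$$
*Then for every sequence $(w_k)_{k\ge0}$ in $\mathbb F_p$, there are $k\ge0$ and $a_j\in A_j$ with*
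$$x_1^ka_1+x_2^ka_2+x_3^ka_3=w_k .$$

*Proof.* Since $\mathbb F_p^\times$ is cyclic, $N$ is the least common multiple of the orders of $x_1/x_3$ and $x_2/x_3$. Hence
$$(\xi,k)\longmapsto(\xi x_1^k,\xi x_2^k,\xi x_3^k)$$
is a bijection from $\mathbb F_p^\times\times\{0,\dots,N-1\}$ onto a subgroup $L$ of $(\mathbb F_p^\times)^3$. We claim that for nonnegative functions $f_j$ on $\mathbb F_p^\times$,
$$\sum_{y\in L}f_1(y_1)f_2(y_2)f_3(y_3)\le N^{1/2}\|f_1\|\,\|f_2\|\,\|f_3\|, \tag{4}$$
where $\|\cdot\|$ is the $\ell^2$ norm for counting measure.

Write $\mathbb F_p^\times=H_1\times H_2$. Here $H_1$ is the product of the Sylow $q$-subgroups for which
$$v_q(\operatorname{ord}(x_1/x_3))\ge v_q(\operatorname{ord}(x_2/x_3)),$$
and $H_2$ is the product of the others. Their orders are coprime, so $L=L_1\times L_2$ with $L_i=L\cap H_i^3$. Let $N_i$ be the order of the $H_i$-component of $x_i/x_3$. Then $N=N_1N_2$ and $|L_i|=N_i|H_i|$.

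By the choice of $H_1$, an element $y\in L_1$ with $y_1=y_3$ also has $y_2=y_3$. So $y\mapsto(y_1,y_3)$ is injective on $L_1$. The map $y\mapsto y_2$ sends $L_1$ onto $H_1$ with fibres of size $N_1$. For nonnegative functions $g_j$ on $H_1$, Cauchy–Schwarz therefore gives
$$\sum_{y\in L_1}\prod_jg_j(y_j)\le\Big(\sum_{y\in L_1}g_1(y_1)^2g_3(y_3)^2\Big)^{1/2}\Big(\sum_{y\in L_1}g_2(y_2)^2\Big)^{1/2}\le N_1^{1/2}\prod_j\|g_j\|.$$
Exchanging the indices $1$ and $2$ gives the same inequality for $L_2$, with $N_2$ in place of $N_1$.

For $z\in H_2$, put $F_j(z)=\big(\sum_{y\in H_1}f_j(yz)^2\big)^{1/2}$. Applying the two inequalities in turn, we get
$$\sum_{z\in L_2}\sum_{y\in L_1}\prod_jf_j(y_jz_j)\le N_1^{1/2}\sum_{z\in L_2}\prod_jF_j(z_j)\le N^{1/2}\prod_j\|f_j\|.$$
This proves (4).

Now write $e_p(z)=e^{2\pi iz/p}$, $\widehat A_j(\xi)=\sum_{a\in A_j}e_p(\xi a)$ and $\Pi=|A_1||A_2||A_3|$. The number of solutions with $0\le k<N$ is
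$$\frac1p\sum_{\xi\in\mathbb F_p}\sum_{k=0}^{N-1}e_p(-\xi w_k)\prod_{j=1}^3\widehat A_j(\xi x_j^k).$$
The terms with $\xi=0$ contribute $N\Pi/p$. By Parseval, $\sum_{\xi\ne0}|\widehat A_j(\xi)|^2<p|A_j|$. By (4), the total contribution of the other terms has absolute value strictly less than
$$\frac{(Np^3\Pi)^{1/2}}p\le\frac{N\Pi}p .$$
So a solution exists. ∎

## 5. Proof of Theorem B

Put $c_j=|C_j|$, $r_j=r(C_j)$ and $\lambda_j=\lambda_{C_j}$. Since $\theta<2/3$, each $r_j$ is positive. Thus $D(C_j)$ is nonempty, which forces $c_j\in D(C_j)$. With $\Phi_e$ the $e$-th cyclotomic polynomial, define
$$\Theta_j=\prod_{e\in D(C_j)}\Phi_e,\qquad\Psi_j=\frac{X^m-1}{\Theta_j}\qquad(j=1,2,3).$$
Then $\Theta_j$ has degree $r_j$, divides $X^{c_j}-1$, and is coprime to $\Psi_j$. By the definition of $D(C_j)$,
$$X^{|C|}-1\mid\Psi_j\qquad\text{for every cycle }C\ne C_j. \tag{5}$$
In particular, $\Psi_j(1)=0$.

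Identify $\mathbb Z^{r_j}$ with the integer polynomials of degree less than $r_j$, and define
$$t_j(v)=\sum_{\alpha\in C_j}\beta_\alpha\,\alpha^{[v\Psi_j]}\qquad(v\in\mathbb Z^{r_j}).$$
The automorphism $\sigma$ permutes the summands. So for $p\in\mathcal P_\sigma$, the set $A_j$ of values of $t_j$ modulo $\mathfrak P$ lies in $\mathbb F_p$.

**Step 1: separating the variables.** For $k\ge0$ and $v_j\in\mathbb Z^{r_j}$, take
$$n=k\Psi_0(p)+\sum_{j=1}^3v_j(p)\Psi_j(p).$$
By (2), (3) and (5), we have $\alpha^n\equiv\lambda_j^k\,\alpha^{[v_j\Psi_j]}$ for $\alpha\in C_j$, and $\alpha^n\equiv\lambda_C^k$ for $\alpha$ in any other cycle $C$. Therefore
$$u_n\equiv\sum_{j=1}^3\lambda_j^k\,t_j(v_j)+\sum_{C\ne C_1,C_2,C_3}\lambda_C^k\sum_{\alpha\in C}\beta_\alpha\pmod{\mathfrak P}. \tag{6}$$
The last double sum reduces into $\mathbb F_p$ and does not depend on the $v_j$.

Let $N$ be the order of the reduction of $\langle\lambda_1/\lambda_3,\lambda_2/\lambda_3\rangle$ modulo $\mathfrak P$. Given $a\in\mathbb F_p$, let $w_k$ be $a$ minus the last double sum in (6). Lemma 3 then shows that $u$ takes the value $a$ modulo $p$, provided that
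$$N|A_1||A_2||A_3|\ge p^3. \tag{7}$$

**Step 2: the hypotheses of Lemma 2.** For $\alpha\in C_j$, put $\chi_\alpha(v)=\alpha^{[v\Psi_j]}$. If $\chi_\alpha(v)=1$, then $X^{c_j}-1\mid v\Psi_j$ by (1). Hence $\Theta_j\mid v$, and so $v=0$. Thus $\chi_\alpha$ is injective.

For $0<i<c_j$, the value of $\chi_{\sigma^i\alpha}/\chi_\alpha$ at the constant polynomial $1$ is $\alpha^{[(X^i-1)\Psi_j]}$. The polynomial $(X^i-1)\Psi_j$ does not vanish at a primitive $c_j$-th root of unity, because $c_j\in D(C_j)$. By (1), this value is not a root of unity. So Lemma 2 applies to $t_j$, with rank $r_j$.

The homomorphism $(a,b)\mapsto(\lambda_1/\lambda_3)^a(\lambda_2/\lambda_3)^b$ is injective by (I), since the $\lambda_j$ are monomials of equal positive degree in disjoint sets of roots. So Lemma 2 applies to it as well, with $c=1$ and rank $r_0=2$.

**Step 3: counting exceptions.** Put
$$Y_j=x^{\kappa r_j/(r_j+1)}\qquad(j=0,1,2,3).$$
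Since $\sum_{j=0}^3r_j/(r_j+1)=11/3-\theta=3/\kappa$, we have $Y_0Y_1Y_2Y_3=x^3$. Also $Y_j^{1+1/r_j}=x^\kappa$. By Lemma 2, all but $O(x^\kappa)$ primes $p\in\mathcal P_\sigma$ satisfy $N>Y_0$ and $|A_j|>Y_j$ for $j=1,2,3$. Every such prime with $p\le x$ satisfies (7). ∎

## 6. Proof of Theorem A

The polynomial $P$ is irreducible, so it is the minimal polynomial of $u$. Hypothesis (I) holds by Lemma 1. Call $\sigma$ *good* if it satisfies the hypothesis of Theorem B. By that theorem and the Chebotarev density theorem, $\delta(u)$ is at least the proportion of good elements of $G$.

**Positivity.** In $S_d$ with $d\ge16$, take cycles of lengths $4,5,7$ and fix all other points. Their values of $r$ are $3,4,6$, so
$$\theta=\tfrac14+\tfrac15+\tfrac17=\tfrac{83}{140}<\tfrac23 .$$
In $A_d$ with $d\ge19$, use lengths $3,5,11$, which give $\theta=103/165<2/3$.

**Large $d$.** We show that a uniformly random $\sigma\in S_d$ is not good with probability $O((\log d)^2/d)$. For $A_d$ the probability is at most twice as large.

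The probability of having at most two cycles is $\frac1d\big(1+\sum_{j<d}\frac1j\big)$. Otherwise, let $a\ge b\ge c$ be the three largest cycle lengths. Suppose that none of the following occurs:

1. $b\mid a$ or $c\mid a$;
2. $c\mid b$ or $c\le6$;
3. there is a fourth cycle of length $c$.

Then each of $a,b,c$ divides no other cycle length and is at least $7$. Since $\varphi(e)\ge4$ for $e\ge7$, we get $\theta\le3/5$, so $\sigma$ is good.

Let $\rho_c(\ell)$ be the probability that a random permutation of $\ell$ points has no cycle longer than $c$, with $\rho_c(0)=1$. The cycle through a given point has uniformly distributed length. Hence
$$\rho_c(\ell)=\frac1\ell\sum_{j=1}^c\rho_c(\ell-j)\qquad(\ell\ge c),$$
and induction gives $\rho_c(\ell)\le1/\lfloor\ell/c\rfloor!$.

Put $\ell=d-a-b-c$. By choosing the three cycles first, we see that a given triple $(a,b,c)$ occurs with probability at most $\rho_c(\ell)/(abc)$. It occurs together with event 3 with probability at most $\rho_c(\ell-c)/(abc^2)$, and then $\ell\ge c$. Since $d\le a(3+\ell/c)$, these two probabilities are respectively
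$$\ll\frac{2^{-\ell/c}}{d\,bc}\qquad\text{and}\qquad\ll\frac{2^{-\ell/c}}{d\,bc^2}.$$

We sum over $b,c,\ell$. The sum of $2^{-\ell/c}$ over $\ell\ge0$ is $O(c)$. It is $O(1)$ if $\ell$ is confined to one residue class modulo $b$ or modulo $c$, as happens in each case of event 1. Hence events 1 and 3 have probability
$$\ll\frac1d\sum_{b,c\le d}\frac1{bc}\ll\frac{(\log d)^2}d .$$
Event 2 has probability
$$\ll\frac1d\sum_{b\le d}\frac1b\Big(6+\sum_{c\mid b}1\Big)\ll\frac{(\log d)^2}d .\qquad∎$$

## 7. Proof of Theorem C

Here we isolate a group of rank one and control its index, following the scheme of [JP, Theorem 4.1]. We then vary $n$, as in [J1].

### 7.1. Reduction to an index condition

Put $\varepsilon=1$ if $\sigma$ has exactly two cycles, and $\varepsilon=-1$ otherwise. In the second case $m$ is even. Let $\Psi=(X^m-1)/(X-\varepsilon)$. We define $\gamma,\lambda\in F^\times$ and integers $e_\alpha$ as follows.

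- If $\varepsilon=1$, let $C,C'$ be the two cycles. Put $\gamma=\lambda_C/\lambda_{C'}$ and $\lambda=\lambda_{C'}$. Put $e_\alpha=1$ on $C$ and $e_\alpha=0$ on $C'$.
- If $\varepsilon=-1$, let $C$ be the unique cycle of even length, and fix $\alpha_1\in C$. Put $\gamma=\alpha_1^{[\Psi]}$ and $\lambda=1$. Put $e_{\sigma^i\alpha_1}=(-1)^i$, and $e_\alpha=0$ outside $C$.

In both cases,
$$\sigma\gamma=\gamma^\varepsilon,\qquad e_{\sigma\alpha}=\varepsilon e_\alpha,\qquad\alpha^{[\Psi]}=\lambda\gamma^{e_\alpha}. \tag{8}$$
For $\varepsilon=-1$, this uses that $X^c-1\mid\Psi$ for every odd $c\mid m$. The number $\gamma$ is not a root of unity. For $\varepsilon=1$ this follows from (I). For $\varepsilon=-1$ it follows from (1), since $\Psi(1)=0$ and $\Psi(-1)\ne0$.

Let $T_p=\{z\in\overline{\mathbb F}_p^\times:z^p=z^\varepsilon\}$, a cyclic group of order $p-\varepsilon$. By (8), the reduction of $\gamma$ modulo $\mathfrak P$ lies in $T_p$. Let $i_p$ be the index of the subgroup it generates. By (3) and (8),
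$$u_{n+k\Psi(p)}\equiv\lambda^k\sum_\alpha\beta_\alpha\alpha^n\gamma^{ke_\alpha}\pmod{\mathfrak P}.$$
For an integer $h\ge2$, put
$$Q_n(Z)=\sum_\alpha\beta_\alpha\alpha^nZ^{he_\alpha}.$$
If $i_p\mid h$, then every $h$-th power in $T_p$ is a power of $\gamma$ modulo $\mathfrak P$. So $p$ divides $u$ whenever $i_p\mid h$ and some $Q_n$ has a root in $T_p$ modulo $\mathfrak P$. Theorem C therefore follows from Lemmas 4 and 5, on letting $\eta\to0$.

### 7.2. The index

**Lemma 4.** *Assume GRH. For every $\eta>0$ there is $h\ge2$ such that the primes $p\in\mathcal P_\sigma$ with $i_p\nmid h$ have upper density at most $\eta$.*

*Proof.* Fix a large $t$. We count the primes $p\le x$ for which $i_p$ has a prime factor $q>t$. To turn this into a splitting condition we pass to a subfield, an idea of Roskam [R1].

Let $E$ be the fixed field of $\sigma$, and put
$$M_q=F(y:y^q=\gamma),\qquad L_q=E(y+y^{-1}:y^q=\gamma).$$
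Both fields are Galois over $E$, because $\sigma\gamma=\gamma^{\pm1}$. For large $q$, Kummer theory gives $[M_q:F]=q(q-1)$. Two distinct $q$-th roots of $\gamma$ generate $M_q$ over $F$, and each has degree at most two over $L_q$. Hence $[L_q:E]\ge q(q-1)/4$.

The field $L_q$ is unramified outside $q$ and a fixed finite set of primes. So $\log|\operatorname{disc}L_q|\ll[L_q:\mathbb Q]\log q$, by [Se, §1].

Suppose that $q\mid i_p$. Then $q\mid p-\varepsilon$, and every $q$-th root of the reduction of $\gamma$ lies in $T_p$. The prime $\mathfrak p=\mathfrak P\cap E$ has norm $p$ and is unramified in $M_q$. Let $\tau\in\operatorname{Gal}(M_q/E)$ be the Frobenius element at a prime above $\mathfrak P$. If $y^q=\gamma$, then $\tau y$ and $y^\varepsilon$ are $q$-th roots of $\gamma^\varepsilon$ with the same reduction. They are equal because $p\ne q$. Thus $\tau$ fixes $L_q$, and $\mathfrak p$ splits completely in $L_q$.

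We now treat three ranges of $q$.

- For $t<q\le\sqrt x/(\log x)^2$, the effective Chebotarev theorem under GRH [LO, Se] gives $O(\pi(x)/q^2+\sqrt x\log x)$ primes for each $q$. The total is $O(\pi(x)/t)+o(\pi(x))$.
- For $\sqrt x/(\log x)^2<q\le\sqrt x\log x$, we use only $p\equiv\varepsilon\pmod q$. The Brun–Titchmarsh inequality and Mertens' theorem give $O\big(\pi(x)\sum_q1/q\big)=o(\pi(x))$ primes.
- For $q>\sqrt x\log x$, the order of $\gamma$ modulo $\mathfrak P$ is at most $2\sqrt x/\log x$. Lemma 2 with $c=r=1$ gives $O(x/(\log x)^2)$ primes.

Choose $t$ so that these primes have upper density at most $\eta/2$. Choose $a\ge1$ with $\sum_{q\le t}1/\varphi(q^a)\le\eta/2$, and put $h=\prod_{q\le t}q^a$. If $i_p\nmid h$ and $i_p$ has no prime factor above $t$, then $p\equiv\varepsilon\pmod{q^a}$ for some $q\le t$. These primes have upper density at most $\eta/2$. ∎

### 7.3. The roots

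We use Zannier's Hilbert irreducibility theorem for cyclic subgroups of tori [Za, Theorem 1], in the following polynomial form.

> **Zannier's theorem.** Let $K$ be a number field and let $g_1,\dots,g_r\in K^\times$ be multiplicatively independent. Let $Q\in K[X_1,\dots,X_r,Z]$ have positive degree in $Z$. Suppose that $Q(X_1^M,\dots,X_r^M,Z)$ is irreducible over $\overline{\mathbb Q}$ for every $M\ge1$. Then, for infinitely many integers $n$, the polynomial $Q(g_1^n,\dots,g_r^n,Z)$ is irreducible over $K$ and has degree $\deg_ZQ$.

**Lemma 5.** *Fix $h\ge2$. For all $p\in\mathcal P_\sigma$ outside a set of density zero, some $Q_n$ has a root in $T_p$ modulo $\mathfrak P$.*

*Proof.* Fix $\alpha_0\in R$ and put $e_*=\min_\alpha e_\alpha$. Take variables $X_\alpha$ for $\alpha\ne\alpha_0$, set $X_{\alpha_0}=1$, and define
$$Q(X,Z)=\sum_\alpha\beta_\alpha X_\alpha Z^{h(e_\alpha-e_*)}.$$
Its degree in $Z$ is $h$ or $2h$.

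We claim that $Q(X^M,Z)$ is absolutely irreducible for every $M\ge1$. No variable divides it, so in a nontrivial factorization neither factor is a monomial. The substitution
$$Z=W^M,\qquad X_\alpha=Y_\alpha W^{-h(e_\alpha-e_{\alpha_0})}$$
sends distinct monomials to distinct Laurent monomials. It turns $Q(X^M,Z)$ into a power of $W$ times
$$\beta_{\alpha_0}+\sum_{\alpha\ne\alpha_0}\beta_\alpha Y_\alpha^M .$$
This Fermat polynomial in $d-1\ge2$ variables is irreducible, because it defines a smooth projective hypersurface of positive dimension. So it is not a product of two non-units of the Laurent polynomial ring. This proves the claim.

Let $\mathcal Z_n$ be the set of roots of $Q_n$ in $\overline{\mathbb Q}^\times$. The numbers $\alpha/\alpha_0$, for $\alpha\ne\alpha_0$, are multiplicatively independent by (I). So, for every number field $K\supset F$, Zannier's theorem gives an $n$ such that $\mathcal Z_n$ is a single Galois orbit over $K$, of size $h$ or $2h$.

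Put $K_0=F$. Given $K_{j-1}$, choose such an integer $n_j$ for $K=K_{j-1}$. Let $K_j$ be the Galois closure of $K_{j-1}(\mathcal Z_{n_j})$ over $\mathbb Q$.

Suppose that $\tau\in\operatorname{Gal}(K_j/\mathbb Q)$ extends $\sigma$. Applying $\tau$ to the equation $Q_{n_j}(z)=0$ and using $e_{\sigma\alpha}=\varepsilon e_\alpha$ shows that $z\mapsto(\tau z)^\varepsilon$ permutes $\mathcal Z_{n_j}$. Fix $z\in\mathcal Z_{n_j}$. Then $\tau^{-1}(z^\varepsilon)\in\mathcal Z_{n_j}$. By transitivity, a proportion $1/|\mathcal Z_{n_j}|\ge1/(2h)$ of the elements $\nu\in\operatorname{Gal}(K_j/K_{j-1})$ satisfy $\tau\nu z=z^\varepsilon$.

Let $\mathcal B_J$ be the set of extensions $\tau$ of $\sigma$ to $K_J$ such that $\tau z\ne z^\varepsilon$ for all $z\in\mathcal Z_{n_1}\cup\dots\cup\mathcal Z_{n_J}$. By induction on $J$,
$$|\mathcal B_J|\le\Big(1-\frac1{2h}\Big)^J[K_J:F].$$
This set is stable under conjugation by $\operatorname{Gal}(K_J/F)$. So the union of its conjugates in $\operatorname{Gal}(K_J/\mathbb Q)$ has at most $[F:\mathbb Q]\,|\mathcal B_J|$ elements. By the Chebotarev density theorem, the primes whose Frobenius class meets $\mathcal B_J$ have density at most $(1-1/(2h))^J$.

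For any other sufficiently large $p\in\mathcal P_\sigma$, the Frobenius element $\tau$ at a prime of $K_J$ above $\mathfrak P$ satisfies $\tau z=z^\varepsilon$ for some $j\le J$ and some $z\in\mathcal Z_{n_j}$. The reduction of $z$ is then a root of $Q_{n_j}$ in $T_p$. Letting $J\to\infty$ proves the lemma, and with it Theorem C. ∎
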